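\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\ind{\operatorname{ind}}
\newcommand\val{\operatorname{val}}
\newcommand\cost{\operatorname{cost}}
\newcommand\gain{\operatorname{gain}}
\newcommand\cJ{\mathcal J}
\newcommand\cU{\mathcal U}
\newcommand\eps{\varepsilon}
\newcommand\gf{\varphi}
\newcommand\me{\mathrm e}

\title{Upper tails for induced subgraph counts in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cohen Antonir found the logarithmic asymptotics of the upper tail for the number of induced $4$-cycles in the sparse random graph $G(n,p)$.

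We treat induced copies of an arbitrary graph of maximum degree at least two, for $p\to0$ and down to any power of $n$ above the appearance threshold. We show that the logarithm of the upper tail probability, divided by the usual scale $M\log(1/p)$, converges, and that the limit is given by a variational problem over finite weighted graphs. We also characterise when the limit is non-zero, and evaluate it in several cases.
\end{abstract}

\maketitle

\section{Introduction}\label{Sintro}

Let $H$ be a fixed graph with maximum degree $\Delta\ge2$. The upper tail problem asks for the probability that $G(n,p)$ contains at least $1+\delta$ times the expected number of copies of $H$. Janson, Oleszkiewicz and Ruci\'nski \cite{JOR} found an explicit quantity $M$ such that minus the logarithm of this probability lies between constant multiples of $M$ and $M\log(1/p)$. For constant $p$, the asymptotics follow from the large deviation principle of Chatterjee and Varadhan \cite{CV}.

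There has been much progress in the case $p\to0$. Bhattacharya, Ganguly, Lubetzky and Zhao \cite{BGLZ}, building on Chatterjee and Dembo \cite{CD}, showed that for slowly decreasing $p$ the larger scale is the right one, and that the constant is governed by an independence polynomial. Harel, Mousset and Samotij \cite{HMS} and Basak and Basu \cite{BB} treated connected regular graphs at essentially all densities. For connected irregular graphs, Basak and Karmakar \cite{BK} reached $p\gg n^{-1/\Delta}$. Cohen Antonir, Harel, Mousset and Samotij \cite{CHMS} went further by a small power of $n$, and almost to the appearance threshold for a special class of graphs.

Much less is known about the number $X$ of \emph{induced} copies. This variable is not monotone, and the cliques and vertices of full degree that are optimal for ordinary copies usually produce no induced copies at all. Cook, Dembo and Pham \cite{CDP} reduced the problem, for slowly decreasing $p$, to a mean-field variational problem, but did not solve the latter. Cohen Antonir \cite{CA} then treated $H=C_4$. He found infinitely many phase transitions, and a range of $p$ where the mean-field approximation is false. We know of no other non-complete graph for which the asymptotics are in the literature.

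We prove here that, for every $H$,
\begin{equation}\label{main0}
-\log\P\bigl(X\ge(1+\delta)\E X\bigr)=\bigl(c_H(\delta)+o(1)\bigr)M\log(1/p),
\end{equation}
with an explicitly described constant $c_H(\delta)$ that also depends on the regime of $p$. The result covers all $p$ with $n^{-1/\Delta}\ll p\ll1$, and all $p\sim\lambda n^{-\theta}$ of larger order than the appearance threshold. The graph $H$ need not be regular or connected.

The proof starts from the moment argument of \cite{JOR,HMS,CA}, which shows that the upper tail is caused by a small subgraph. We measure the degrees in this subgraph on a logarithmic scale and round them at a random threshold. This turns the subgraph into a finite pattern, which can be blown up again for any larger $n$. The rounding preserves, on average, both the number of copies and the entropy, so it is not necessary to know what the optimal subgraphs look like. The need for an entropy term was discovered in \cite{CA,CHMS}. Patterns with vertex classes of three orders of magnitude are used for extremal counting problems by Day and Sarkar \cite{DS} and by Kuang, Sun, Wang and Zeng \cite{KSWZ}.

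Sections \ref{Sdef}--\ref{Stemp} define the variational problem and establish its basic properties.

Section \ref{Smain} states the main result (Theorem \ref{Tmain}). For $p\gg n^{-1/\Delta}$ it leads to an induced analogue of the formula in \cite{BGLZ} (Theorem \ref{TA}), which is explicit for almost all graphs. Several examples are given, among them all complete bipartite graphs for $p$ below $n^{-1/\Delta}$.

Section \ref{Spf} contains the proof of the main result.

\begin{remark}
Two limitations should be stated. First, for some graphs and some densities below $n^{-1/\Delta}$ we have $c_H(\delta)=0$. We give a finite criterion for this, but \eqref{main0} then says only that the true order is smaller than $M\log(1/p)$. Secondly, we do not consider densities within a factor $n^{o(1)}$ of the appearance threshold, and at finitely many exponents $\theta$ we need more information on $p$ than $p=n^{-\theta+o(1)}$.
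\end{remark}

\section{Definitions and notation}\label{Sdef}

Graphs are finite and simple, and may have isolated vertices. A graph $J$ has $v_J$ vertices and $e_J$ edges, and we put $v:=v_H$ and $m(H):=\max_{J\subseteq H}e_J/v_J$. We write $x_+:=\max(x,0)$ and $(k)_a:=k(k-1)\cdots(k-a+1)$. Unspecified limits are as $n\to\infty$.

An \emph{induced embedding} of $J$ in $F$ is an injection $\gf:V(J)\to V(F)$ that maps edges to edges and non-edges to non-edges; $\ind(J,F)$ is the number of these. We let $X:=\ind(H,G(n,p))$ and
\[
\mu_J:=n^{v_J}p^{e_J},\qquad L:=\log(1/p).
\]
Thus $\E X\sim\mu_H$ when $p\to0$.

\subsection{Fractional independence}
The fractional independence number $\alpha_J$ is the maximum of $\sum_u w_u$ over all $w:V(J)\to[0,1]$ with $w_u+w_{u'}\le1$ for every edge $uu'$. We use two standard facts, see \cite{NT} and \cite[Chapter 30]{Schrijver}. First, the maximum is attained by some $w$ with values in $\{0,\frac12,1\}$. Secondly, $J$ has a spanning subgraph whose components $P$ are single vertices, edges and odd cycles, such that
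\begin{equation}\label{pieces}
\alpha_J=\sum_P\alpha_P .
\end{equation}
We call these components \emph{pieces}. Here $\alpha_P=1$ for a single vertex and $\alpha_P=v_P/2$ otherwise, so exactly $2\alpha_J-v_J$ pieces are single vertices.

For an arbitrary $w:V(J)\to[0,1]$, the \emph{excess} of an edge $f=uu'$ is $\xi(f):=(w_u+w_{u'}-1)_+$, and we define
\begin{equation}\label{omega}
\omega_J(w):=\sum_{u\in V(J)}w_u-\sum_{f\in E(J)}\xi(f)\le\alpha_J .
\end{equation}
The inequality follows by going through the edges and lowering the weight of one endpoint by the current excess.

\subsection{The three regimes}
We consider the following regimes, and define in each two numbers $d$ and $D$.
\begin{enumerate}
\item[(A)] $p\to0$ and $np^\Delta\to\infty$. Let $d:=np^\Delta$ and $D:=n$.
\item[(B)] $np^\Delta\to\lambda\in(0,\infty)$. Let $d:=1$ and $D:=n$.
\item[(C)] $p=n^{-\theta+o(1)}$ with $1/\Delta<\theta<1/m(H)$, and \eqref{pilim} below holds. Let $d:=1$ and $D:=\min_J\mu_J^{1/\alpha_J}$, taking the minimum over non-empty $J\subseteq H$ without isolated vertices.
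\end{enumerate}
We put
\[
M:=dD,\qquad R:=D/d,\qquad \kappa:=\lim\frac{\log R}{L},\qquad \beta:=\lim\frac{\log(n/D)}{L}.
\]
Up to a constant factor, $M$ is the quantity in \cite{JOR}. In (A) and (B) we have $\kappa=\Delta$ and $\beta=0$. In (C) we have $D=n^{\gamma+o(1)}$, where $\gamma>0$ since $\theta<1/m(H)$, and $\gamma<1$ by considering $J=K_{1,\Delta}$. Then $\kappa=\gamma/\theta$ and $\beta=(1-\gamma)/\theta>0$.

For every subgraph $J$ of $H$,
\begin{equation}\label{sigma}
\frac{d^{v_J}R^{\alpha_J}}{\mu_J}=p^{\sigma_J+o(1)},
\qquad \sigma_J:=(\kappa+\beta)v_J-\kappa\alpha_J-e_J\ge0 .
\end{equation}
In (A) and (B) the inequality holds because $e_J\le\Delta(v_J-\alpha_J)$. In (C) it holds by the definition of $D$, since an isolated vertex adds $\beta$ to $\sigma_J$.

The family $\cJ$ contains one subgraph for each non-empty subset of $E(H)$. Its vertex set is $V(H)$ in (A) and (B), and the set of endpoints of its edges in (C). We call $J\in\cJ$ \emph{critical} if $\sigma_J=0$. Critical subgraphs exist; in (A) and (B), take a star with $\Delta$ edges together with isolated vertices. We require that
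\begin{equation}\label{pilim}
d^{v_J}R^{\alpha_J}/\mu_J\to\pi_J\in(0,\infty)\qquad\text{for every critical $J$.}
\end{equation}
This holds with $\pi_J=1$ in (A) and with $\pi_J=\lambda^{-e_J/\Delta}$ in (B). In (C) it holds whenever $p\sim\lambda n^{-\theta}$. It also holds automatically, with $\pi_J=1$, unless $\theta$ belongs to the finite set $\Theta_H$ of points where two different lines $\theta\mapsto(v_J-\theta e_J)/\alpha_J$ cross.

\subsection{Weighted graphs}
A \emph{weighted graph} is a graph with a function $w$ from its vertices to $\{0,\frac12,1\}$. Vertices of weight $0$, $\frac12$ and $1$ are called \emph{hubs}, \emph{middle vertices} and \emph{leaves}; a leaf may have any degree. An edge $uu'$ is \emph{light}, \emph{balanced} or \emph{sparse} according as $w_u+w_{u'}$ is less than, equal to or greater than $1$. Note that no edge at a leaf is light, and that every sparse edge contains a leaf. The \emph{value} of a set $S$ of edges is
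\begin{equation}\label{val}
\val(S):=\sum_{f\in S\text{ not light}}\bigl(1-\kappa\xi(f)\bigr)-\beta\cdot\#\{\text{leaves incident to }S\},
\end{equation}
and $\val(F):=\val(E(F))$.

A weighted graph $(J,w)$ is \emph{tight} if $J$ is critical and $\omega_J(w)=\alpha_J$. A \emph{block} of it is one of the following: a sparse edge; a non-isolated leaf together with all its edges; two adjacent leaves together with all their edges. The value of a block is $\sum_f(1-\kappa\xi(f))-\beta k$, where $f$ runs over its edges and $k=0,1,2$ in the three cases. We say that the problem is \emph{degenerate} if some block of some tight weighted graph has value $0$. This is a finite condition on $H$, $\kappa$ and $\beta$.

\subsection{Templates}
Let $(F,w)$ be a weighted graph. A \emph{tight copy} of $J$ in $F$ is an induced embedding $\gf$ such that $(J,w\circ\gf)$ is tight; $N_J(F)$ is the number of these. We say that $F$ is \emph{reduced} if each of its edges is the image of an edge under some tight copy.

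A \emph{template} $T=(F,w,h,\ell)$ is a reduced weighted graph together with two numbers $h,\ell>0$. In (B) and (C) we require $h=1$. In (A) and (B) we require that $F$ has at most $1/\ell$ leaves. Define
\begin{gather}
\gain(T):=\sum_{J\text{ critical}}\pi_J\,h^{v_J-\alpha_J}\ell^{\alpha_J}N_J(F),
\qquad \cost(T):=h\ell\val(F),\\
c_H(\delta):=\inf\{\cost(T):\gain(T)\ge\delta\}.\label{cH}
\end{gather}
Nothing here depends on $n$. One should think of a vertex of weight $w$ as representing $(hd)^{1-w}(\ell D)^w$ vertices of $G(n,p)$, and of a non-light edge as representing $h\ell M$ edges. The two negative terms in \eqref{val} are then the entropy gained from the positions of the sparse edges and of the leaves.

\section{Preliminaries on templates}\label{Stemp}

For any subgraph $J$ of $H$ and any weighting $w$, let
\begin{equation}\label{Lambda}
\Lambda(J,w):=\sum_{f\in E(J)}\bigl(1-\kappa\xi(f)\bigr)-\sum_{u\in V(J)}\bigl(\beta+\kappa(1-w_u)\bigr).
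\end{equation}
Then $\Lambda(J,w)=-\sigma_J-\kappa(\alpha_J-\omega_J(w))\le0$. For $J\in\cJ$, equality holds if and only if $(J,w)$ is tight.

\begin{lemma}\label{Ltight}
\begin{enumerate}
\item[(i)] If $(J,w)$ is tight, then for any choice of pieces, every single-vertex piece is a leaf, no edge of a piece is light, and every sparse edge is a piece. In particular, the sparse edges form a matching.
\item[(ii)] Every block of a tight weighted graph has non-negative value.
\item[(iii)] In \textup{(A)} and \textup{(B)}, a weighted graph $(J,w)$ with $J\in\cJ$ is tight if and only if all its edges are balanced and all vertices other than leaves have degree $\Delta$ in $J$. In particular, these regimes are not degenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): We have $\omega_J(w)\le\sum_P\omega_P(w)\le\sum_P\alpha_P=\alpha_J$, so equality holds throughout. The first equality says that no edge outside the pieces is sparse. For a vertex $u$, $\omega_P=w_u$, and for an edge $uu'$, $\omega_P=\min(w_u+w_{u'},1)$. For a cycle, $\omega_P$ is the sum over its edges of $\frac12(w_u+w_{u'})-\xi(uu')$, and each term is at most $\frac12$, with equality only for a balanced edge.

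(ii): Let $J'$ be obtained by deleting the block, which in the case of a sparse edge means deleting the edge only. By \eqref{Lambda}, the value of the block is $\Lambda(J,w)-\Lambda(J',w)=-\Lambda(J',w)\ge0$.

(iii): When $\kappa=\Delta$ and $\beta=0$, we can rewrite \eqref{Lambda} as
\begin{equation}\label{LambdaA}
\sum_{uu'\in E(J)}\bigl(w_u+w_{u'}-1-\Delta\xi(uu')\bigr)-\sum_{u\in V(J)}(\Delta-\deg_Ju)(1-w_u).
\end{equation}
Since $\Delta\ge2$, each term in the first sum is at most $0$, with equality only for a balanced edge. The characterisation follows. Every block is then a single leaf with its edges, and has value at least $1$.
\end{proof}

The value is not monotone in general, but the next lemma shows that it is maximal for the full edge set of a reduced graph.

\begin{lemma}\label{Lmono}
Let $F$ be reduced. Then $\val(S)\le\val(F)$ for every $S\subseteq E(F)$; in particular, $\val(F)\ge0$. If the problem is not degenerate, then $\val(F)$ is at least $c_0$ times the number of non-light edges of $F$, for a constant $c_0\in(0,1]$ that does not depend on $F$.
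\end{lemma}

\begin{proof}
Let $Y$ be the set of non-isolated leaves that are not incident to $S$. Then
\begin{equation}\label{diff}
\val(F)-\val(S)=\sum_{f\notin S\text{ not light}}\bigl(1-\kappa\xi(f)\bigr)-\beta|Y|.
\end{equation}
For each $y\in Y$, choose a tight copy that uses an edge at $y$, and let $B_y$ be the block of $y$ in this copy. By Lemma \ref{Ltight}(i), $B_y$ has at most one sparse edge, and its other edges go to hubs.

Two blocks $B_y$ and $B_{y'}$ can share only the edge $yy'$, so the pairs for which this happens are disjoint. For each such pair, replace the two blocks by the block of the adjacent leaves $y,y'$ in the copy chosen for $y$. We now have edge-disjoint blocks, disjoint from $S$, which account for each $y\in Y$ exactly once.

The right-hand side of \eqref{diff} is the sum of the values of these blocks and of the terms $1-\kappa\xi(f)$ for the remaining non-light edges outside $S$. Each such term is either $1$ or the value of a block consisting of a sparse edge. Hence the first claim follows from Lemma \ref{Ltight}(ii). For the second, take $S=\emptyset$ and note that a block has at most $2\Delta$ edges and one of finitely many values.
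\end{proof}

Next we describe how a reduced graph $F$ is blown up. Let $k_0,k_{1/2},k_1$ be positive integers. In (C) we always take $k_w=r^{2w}$ for an integer $r$; in (A) and (B), $F$ has no sparse edges. A \emph{lift} $F'$ of $F$ is constructed as follows. Each vertex of weight $w$ is replaced by $k_w$ clones of the same weight, and each light or balanced edge by a complete bipartite graph. A sparse edge $xy$, where $y$ is a leaf, is replaced by the graph of a map from the clones of $y$ onto the clones of $x$ whose fibres have equal size.

Consider a tight copy in $F$. Its sparse edges form a matching, so we may choose freely an edge of $F'$ over each of them, and a clone of each remaining vertex. Every choice gives a tight copy in $F'$, which is induced because non-edges lift to non-edges. Every edge over the copy is used by some choice, so $F'$ is reduced. If $k_w=r^{2w}$, then counting the choices gives
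\begin{equation}\label{lift}
N_J(F')\ge r^{2\alpha_J}N_J(F),\qquad \val(F')=r^2\val(F).
\end{equation}

\begin{lemma}\label{Lc}
The function $c_H$ is finite and continuous on $(0,\infty)$. It vanishes identically if the problem is degenerate, and is positive otherwise.
\end{lemma}

\begin{proof}
\emph{Finiteness and continuity.} Clearly $c_H$ is non-decreasing. A tight weighted graph gives a template with positive gain. Multiplying $h$ in (A), or $\ell$ in (C), by $t\ge1$ multiplies the cost by $t$ and the gain by at least $t$. Hence $c_H$ is finite and $c_H(t\delta)\le tc_H(\delta)$ in these regimes.

In (B), let $0<s<\frac12$ and take any template, possibly the empty one. Pass to a lift with $k_w=r^{2w}$ and $r$ large, and replace $\ell$ by $\ell':=\ell/r^2$. By \eqref{lift}, this keeps the cost and does not decrease the gain. Add isolated leaves until there are $\lfloor1/\ell'\rfloor$ leaves, and join a new hub to $\lfloor s/\ell'\rfloor$ of them. No two leaves are adjacent, so we obtain new tight copies of a star with isolated vertices. For large $r$ they add at least $\lambda^{-1}2^{-v}s^\Delta$ to the gain. Thus $c_H(\delta+\lambda^{-1}2^{-v}s^\Delta)\le c_H(\delta)+s$ for all $\delta\ge0$, which gives both claims.

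\emph{The degenerate case.} We are in (C). Let $(J,w)$ be tight with a block of value $0$. If the block has one or two leaves, add to $J$ further $r$ copies of these leaves, attached in the same way. The resulting graph $F$ is reduced, $\val(F)=\val(J)$ and $N_J(F)\ge r$.

If the block is a sparse edge, take a lift of $J$, but join the clones of the ends of this edge completely. The resulting graph $F$ is reduced, $\val(F)=r^2\val(J)$ and $N_J(F)\ge r^{2\alpha_J+1}$.

In both cases, $\ell:=(\delta/(\pi_JN_J(F)))^{1/\alpha_J}$ gives a template with gain at least $\delta$, whose cost tends to $0$ as $r\to\infty$.

\emph{The non-degenerate case.} Let a template have $m$ non-light edges and $y$ leaves, where in (C) we count only non-isolated leaves. A cycle of length $k$ has at most $(2m)^{k/2}$ homomorphisms into a graph with $m$ edges. Counting piece by piece, Lemma \ref{Ltight}(i) therefore gives
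\[
h^{v_J-\alpha_J}\ell^{\alpha_J}N_J(F)\le(2h\ell m)^{v_J-\alpha_J}(\ell y)^{2\alpha_J-v_J}.
\]
Here $h\ell m\le\cost(T)/c_0$ by Lemma \ref{Lmono}. Moreover, $\ell y\le1$ in (A) and (B), and $\ell y\le2h\ell m$ in (C). Hence the gain tends to $0$ with the cost.
\end{proof}

\section{The upper tail}\label{Smain}

\begin{theorem}\label{Tmain}
Let $H$ be any graph with maximum degree $\Delta\ge2$, and let $\delta>0$. In each of the regimes \textup{(A)}, \textup{(B)} and \textup{(C)},
\[
\frac{-\log\P\bigl(X\ge(1+\delta)\E X\bigr)}{M\log(1/p)}\longrightarrow c_H(\delta),
\]
where $c_H(\delta)$ is given by \eqref{cH}. The limit is finite. It is positive if and only if the problem is not degenerate, and in particular always in \textup{(A)} and \textup{(B)}.
\end{theorem}

The proof is given in Section \ref{Spf}. In this section we study the constant.

\subsection{Densities above $n^{-1/\Delta}$}
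Let $\mathcal I$ be the family of non-empty independent sets of $H$ that consist of vertices of degree $\Delta$. For $I\in\mathcal I$ and a measurable, not necessarily symmetric, function $U:[0,1]^2\to[0,1]$, let
\[
t_I(U):=\int_{[0,1]^{V(H)}}\prod_{u\in I,\;u'\notin I}U_{uu'}(x_u,x_{u'})\,\mathrm dx,
\]
where $U_{uu'}:=U$ if $uu'\in E(H)$ and $U_{uu'}:=1-U$ otherwise. Define
\begin{gather*}
c^{\mathrm{hub}}_H(\delta):=\inf\Bigl\{y\iint U:\ y>0,\ \sum_{I\in\mathcal I}t_I(U)y^{|I|}\ge\delta\Bigr\},\\
\iota_H:=\sup_F\frac{\ind(H,F)}{e_F^{v/2}} .
\end{gather*}
The polynomial in $y$ is the independence polynomial of \cite{BGLZ}, without its constant term and with each independent set weighted by $t_I(U)$.

\begin{theorem}\label{TA}
Let $H$ be connected and consider the regime \textup{(A)}, where $M=n^2p^\Delta$. Then $c_H(\delta)=c^{\mathrm{hub}}_H(\delta)$ if $H$ is irregular, and
$c_H(\delta)=\min\{c^{\mathrm{hub}}_H(\delta),(\delta/\iota_H)^{2/v}\}$
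if $H$ is regular.
\end{theorem}

\begin{proof}
By Lemma \ref{Ltight}(iii), there are two kinds of tight weighted graphs. For each $I\in\mathcal I$ there is the graph formed by all edges meeting $I$, with weight $0$ on $I$ and $1$ elsewhere. If $H$ is regular, there is also $H$ with all weights $\frac12$. Hence a template is the disjoint union of a bipartite graph between hubs and leaves and a graph on the middle vertices, and both cost and gain are additive.

Suppose that the two parts have costs $x_0,x_1>0$ and gains $g_0,g_1$. Keeping only part $i$ and multiplying $h$ by $(x_0+x_1)/x_i$ gives the original cost, and a gain of at least $(x_0+x_1)g_i/x_i$. For one $i$ this is at least $g_0+g_1$. So it suffices to use one part.

A graph $F$ on middle vertices has cost $h\ell e_F$ and gain $(h\ell)^{v/2}\ind(H,F)$. Deleting edges that lie in no tight copy does not increase the cost or decrease the gain, so these templates give the infimum $(\delta/\iota_H)^{2/v}$.

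For a bipartite template with $k$ hubs, let $y:=hk$. Let $U$ be its adjacency matrix, drawn with steps of lengths $1/k$ and $\ell$ and extended by $0$. The cost is $y\iint U$, and the gain is at most $\sum_It_I(U)y^{|I|}$.

Conversely, given $y$ and $U$, take $k$ hubs and $k$ leaves with independent uniform labels in $[0,1]$, and join them independently with probabilities given by $U$. Put $h:=y/k$ and $\ell:=1/k$. By the second moment method, the cost and the gain converge in probability to the same two expressions as $k\to\infty$. We make the graph reduced as before, and use the continuity of $c_H$.
\end{proof}

The number $\iota_H$ is, up to normalisation, the edge inducibility studied in \cite{WZL,CCLY}. It is known only for special graphs, so a closed formula for all $H$ seems out of reach. Nevertheless, the typical case is explicit.

\begin{example}[almost all graphs]
Let $H$ be connected and irregular, and suppose that its $k$ vertices of degree $\Delta$ are pairwise adjacent. Almost every graph satisfies this with $k=1$ \cite{EW}. Then $\mathcal I$ consists of $k$ singletons, and
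\[
t_{\{u\}}(U)=\int_0^1q(x)^\Delta(1-q(x))^{v-1-\Delta}\,\mathrm dx,\qquad q(x):=\int_0^1U(x,x')\,\mathrm dx'.
\]
We thus have to maximise $q^{\Delta-1}(1-q)^{v-1-\Delta}$, which gives $q=(\Delta-1)/(v-2)$. Hence, in (A) and with $0^0=1$,
\[
c_H(\delta)=\frac\delta k\cdot\frac{(v-2)^{v-2}}{(\Delta-1)^{\Delta-1}(v-1-\Delta)^{v-1-\Delta}} .
\]
For instance, the path with four vertices has $c_H(\delta)=2\delta$.
\end{example}

\begin{example}[the $4$-cycle]
For $H=C_4$, the family $\mathcal I$ has four singletons, each with $t_I(U)\le\frac14\iint U$, and two pairs, each with $t_I(U)\le(\iint U)^2$. Both bounds are attained by $U(x,x')=\mathbf 1\{x'\le\frac12\}$. So $c^{\mathrm{hub}}_H(\delta)$ is the positive root of $x+2x^2=\delta$. Since $\iota_H=2$, see Example \ref{Ebip}, we obtain in (A)
\[
c_{C_4}(\delta)=\sqrt{\delta/2+1/16}-1/4 .
\]
The arXiv version of \cite[Theorem 1.2]{CA} states the larger value $\sqrt{\delta/2+1/128}-1/\sqrt{128}$ for this range. It can be checked directly that ours is attainable: planting a complete bipartite graph with $xn^2p^2$ edges and one side of size $n/2$ multiplies $\E X$ by $1+x+2x^2+o(1)$.
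\end{example}

\subsection{Densities below $n^{-1/\Delta}$}
We first give sufficient conditions for the limit to be positive.

\begin{proposition}\label{Pnd}
In the regime \textup{(C)}, the problem is not degenerate in the following cases.
\begin{enumerate}
\item[(i)] $\theta$ is sufficiently close to $1/\Delta$.
\item[(ii)] $\theta\notin\Theta_H$, and $\alpha_J>v_J/2$ for every critical $J$.
\item[(iii)] $H$ is a forest, $\theta<1$ and $\theta\notin\Theta_H$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i): As $\theta\to1/\Delta$, we have $(\kappa,\beta)\to(\Delta,0)$. There are finitely many pairs $(J,w)$, so for $\theta$ close to $1/\Delta$, the expression \eqref{LambdaA} vanishes for every tight pair. Hence there are no sparse edges, and every block has value at least $1-\beta>0$.

(ii): Suppose that deleting a block of value $0$ from a tight $(J,w)$ leaves $J'$. Then $\Lambda(J',w)=0$, so $\sigma_{J'}=0$ and $\omega_{J'}(w)=\alpha_{J'}$. Since $\beta>0$, the graph $J'$ has no isolated vertices, so it is empty or critical. Since $\theta\notin\Theta_H$, all critical graphs have the same ratio $\rho=\alpha_J/v_J\in(\frac12,1)$. Thus
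\[
\omega_J(w)-\omega_{J'}(w)=\rho\,(v_J-v_{J'}).
\]
For the three kinds of blocks, the right-hand side is $0$, $\rho$ and $2\rho$. The left-hand side is, respectively, negative, an element of $\{0,\frac12,1\}$, and $1$. This is a contradiction.

(iii): A critical forest $J$ with $\alpha_J=v_J/2$ has a perfect matching. Deleting a vertex of degree one then leaves a graph $J'$ with $\alpha_{J'}=\alpha_J$, so $\sigma_{J'}=1-1/\theta<0$. This contradicts \eqref{sigma}, so (ii) applies.
\end{proof}

\begin{example}[complete bipartite graphs]\label{Ebip}
Let $H=K_{a,b}$ with $1\le a\le b$ and $b\ge2$, and let $1/b<\theta<1/a+1/b$. Put $g:=2$ if $a=b$ and $g:=1$ otherwise. We claim that $M=n^{1+a/b}p^a$ for large $n$, and that
\begin{equation}\label{bip}
c_H(\delta)=\Bigl(\frac\delta g\Bigr)^{1/b}\inf_{k\ge a}\frac{k-\beta}{(k)_a^{1/b}},
\qquad \beta=a-\frac a{b\theta},
\end{equation}
where $k$ runs over the integers. For $C_4$ this recovers the infinite sequence of phase transitions found in \cite{CA}.

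Indeed, let $J\in\cJ$ have matching number $\nu\le a$. By K\"onig's theorem, $\alpha_J=v_J-\nu$ and $e_J\le\nu\min(b,\alpha_J)$. Therefore
\[
\frac{v_J-\theta e_J}{\alpha_J}\ge1-\nu\,\frac{\theta\min(b,\alpha_J)-1}{\alpha_J}\ge1-a\Bigl(\theta-\frac1b\Bigr),
\]
with equality throughout only for $J=H$. So $H$ is the only critical graph, and $\pi_H=1$.

Every edge of $H$ is a piece in some decomposition and is avoided by another. Hence, by Lemma \ref{Ltight}(i), all edges of a tight weighting are balanced. Thus one side of size $a$ consists of hubs and the other side of leaves, or else $a=b$ and all weights are $\frac12$.

Let the non-isolated leaves of a template have degrees $k_y\ge a$. They contribute $\ell\sum_y(k_y-\beta)$ to the cost, and at most
\[
g\,\ell^b\sum_{y_1,\dots,y_b}\min_i\,(k_{y_i})_a\le g\Bigl(\ell\sum_y(k_y)_a^{1/b}\Bigr)^b
\]
to the gain. Equality holds asymptotically for $k$ hubs joined to many leaves.

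If $a=b$, then $\ind(H,F)\le2e_F^b$ for every $F$, since an induced embedding is determined by the images of the edges of a perfect matching and the orientation of one of them. Large balanced complete bipartite graphs show that $\iota_H=2$. Middle vertices thus correspond to the limit $k\to\infty$ in \eqref{bip}, and the claim follows.
\end{example}

\begin{example}[degeneracy can persist on an interval]
Let $H$ be a triangle with one pendant edge, and let $\frac23<\theta<1$. Then $M=n^2p^2$, and both the triangle and $H$ are critical. We have $\kappa=2/\theta-2$ and $\beta=2-1/\theta$. Give the triangle weight $\frac12$ and the fourth vertex weight $1$. This weighting is tight, and the block of the leaf has value $1-\kappa/2-\beta=0$. Hence $c_H(\delta)=0$.

The reason is that one can plant a clique on $\eps np$ vertices and compensate by multiplying the degrees of these vertices by a large constant, which costs only $O(M)$. A related mechanism was used for ordinary copies by \v Sileikis and Warnke \cite{SW}; see also \cite{CHMS}. We do not determine the true order in the degenerate cases.
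\end{example}

\section{Proof of Theorem \ref{Tmain}}\label{Spf}

The statements about finiteness and positivity are contained in Lemmas \ref{Lc} and \ref{Ltight}(iii). Write $G:=G(n,p)$ and $\cU:=\{X\ge(1+\delta)\E X\}$. For a graph $F$ on $[n]$, let
\[
\Gamma(F):=\sum_{J\in\cJ}\frac{\ind(J,F)}{\mu_J},
\qquad
\Psi(F):=\sum_\gf p^{|\gf(E(H))\setminus E(F)|},
\]
where $\gf$ runs over the injections $V(H)\to[n]$ that map no non-edge of $H$ to an edge of $F$. The edges of $H$ that such a $\gf$ maps into $F$, if there are any, define a graph $J\in\cJ$, and $\gf$ restricts to an induced embedding of $J$ in $F$. Hence
\begin{equation}\label{Psiup}
\Psi(F)\le\bigl(1+\Gamma(F)\bigr)\mu_H .
\end{equation}
If $e_F=O(M)$, this is asymptotically an equality. Indeed, almost all injections avoid the edges of $F$ altogether, and in (C) an embedding of $J$ can be extended using the $n-o(n)$ isolated vertices of $F$. Consequently, if $e_F=O(M)$,
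\begin{equation}\label{Psilow}
\E(X\mid F\subseteq G)\ge(1-p)^{v^2}\Psi(F)\ge(1-o(1))\bigl(1+\Gamma(F)\bigr)\mu_H .
\end{equation}

\subsection{The lower bound on the probability}
We use the second moment method for a planted model; compare \cite{MNSZ}.

Fix a template $T=(F,w,h,\ell)$ with $\gain(T)>\delta$. In (C), take $k_w=r^{2w}$ with $r:=\lfloor\sqrt{\ell D}\rfloor$. In (A) and (B), take $k_0\sim hd$, $k_1\sim\ell n$ and $k_{1/2}\sim\sqrt{k_0k_1}$, in such a way that a lift has at most $n$ vertices. Any lift $F'$ has $O(M)$ edges, of which $o(M)$ are light, and
\[
\val(F')=(\cost(T)+o(1))M .
\]
Each tight copy of $J$ has $(1+o(1))(hd)^{v_J-\alpha_J}(\ell D)^{\alpha_J}$ lifts, so \eqref{pilim} gives $\Gamma(F')\ge\gain(T)-o(1)$.

We now place a random lift $F'$ on $[n]$. The hubs and the middle vertices get fixed positions, and the leaves are placed by a uniformly random injection into the other vertices. The maps over the sparse edges are chosen uniformly and independently.

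Let $\mathbb Q$ be the law of $G\cup F'$, with $G$ and $F'$ independent. By \eqref{Psilow}, the $\mathbb Q$-expectation of $X$ exceeds $(1+\delta)\E X$ by $\Omega(\mu_H)$. Since $X\le n^v$, this yields $\mathbb Q(\cU)=\Omega(p^{e_H})$. The density of $\mathbb Q$ with respect to $\P$ is the average of $p^{-e_{F'}}\mathbf 1\{F'\subseteq G\}$ over $F'$. Thus the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\P(\cU)\ge\frac{\mathbb Q(\cU)^2}{\E\, p^{-|E(F_1)\cap E(F_2)|}},
\end{equation}
where $F_1$ and $F_2$ are independent copies of $F'$.

Fix $F_1$, and let $E_0$ be the set of its edges that contain no leaf. These edges also belong to $F_2$, and $|E_0|=\val(E_0)+o(M)$. Let $S\subseteq E(F_1)\setminus E_0$ be incident to $y$ leaves. We claim that
\begin{equation}\label{PS}
p^{-|S|}\P\bigl(S\subseteq E(F_2)\bigr)\le p^{-\val(S)-o(M)} .
\end{equation}
In (A) and (B) this is trivial, since $\val(S)=|S|$.

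In (C), the $y$ vertices must be leaves of $F_2$ too, which has probability at most $(O(D)/n)^y=p^{(\beta+o(1))y}$. Given the placement, each sparse edge of $S$ prescribes one value of one of the random maps. A map onto $k$ clones takes $j$ prescribed values with probability at most $(k_1/k)^j/(k_1)_j\le(\me/k)^j$. For a sparse edge $f$, the relevant $k$ is $r^{2\xi(f)}=p^{-\kappa\xi(f)+o(1)}$. This proves \eqref{PS}.

The graph $F_1$ is reduced, so Lemma \ref{Lmono} gives
\[
\val(E_0)+\val(S)=\val(E_0\cup S)\le\val(F_1).
\]
There are $2^{O(M)}$ sets $S$. Summing \eqref{PS}, we see that the denominator in \eqref{CS} is at most $p^{-(\cost(T)+o(1))M}$. Taking the infimum over $T$ and using the continuity of $c_H$, we obtain
\begin{equation}\label{lower}
-\log\P(\cU)\le(c_H(\delta)+o(1))ML .
\end{equation}

\subsection{The upper bound on the probability}
We may assume that the problem is not degenerate, since otherwise $c_H(\delta)=0$. Fix $\eps\in(0,\delta/2)$. A \emph{seed} is a graph $F$ on $[n]$ with $e_F\le ML^2$ and $\Gamma(F)\ge\delta-\eps$. All estimates below are uniform over seeds. The first lemma is the moment argument of \cite{JOR,HMS,CA}.

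\begin{lemma}\label{Lseed}
The probability that $\cU$ holds and $G$ contains no seed is $\exp(-\Omega(ML^2))$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the event that $G$ contains no seed, and let $t:=\lfloor ML^2/e_H\rfloor$. Expand $X^t$ as a sum over tuples $(\gf_1,\dots,\gf_t)$, and let $F_i$ be the graph with edge set $\bigcup_{j\le i}\gf_j(E(H))$.

Suppose that $\mathcal N$ holds and all $\gf_i$ are induced embeddings in $G$. Then, for each $i$, the graph $F_{i-1}$ is not a seed, and $\gf_i$ maps no non-edge to an edge of $F_{i-1}$. A tuple with these properties occurs with probability at most $\prod_ip^{|\gf_i(E(H))\setminus E(F_{i-1})|}$. Summing over $\gf_t,\dots,\gf_1$ in this order and using \eqref{Psiup}, we get
\[
\E(X^t\mathbf 1_{\mathcal N})\le\bigl((1+\delta-\eps)\mu_H\bigr)^t .
\]
The result follows by Markov's inequality.
\end{proof}

Let $\eta:=1/\lceil\sqrt L\rceil$ and $Z:=\{0,\eta,2\eta,\dots,1\}$. Note that $R^\eta=p^{-o(1)}$, while $R^\eta$ exceeds every fixed power of $L$ for large $n$. Given a seed $F$, label each vertex $x$ by a point $z(x)\in Z$ nearest to
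\[
\frac{\log(D/\deg_Fx)}{\log R},
\]
with $z(x):=1$ if $x$ is isolated. For large $n$,
\begin{equation}\label{basic}
2e_F\le d^2R^{1+\eta},\qquad \deg_Fx\le dR^{1-z(x)+\eta},\qquad \#\{x:z(x)=\zeta\}\le dR^{\zeta+\eta},
\end{equation}
where in (C) the last bound counts only non-isolated vertices. For $z(x)=0$ the second bound follows from $\deg_Fx\le\min(n,ML^2)\le DL^2$. For $\zeta<1$ the third follows by summing degrees. For $\zeta=1$ it follows from $D=n$ in (A) and (B), and from the first bound in (C).

The next lemma refines the counting argument of Alon \cite{Alon}.

\begin{lemma}\label{Lgood}
Call an induced embedding $\gf$ of $J\in\cJ$ in a seed $F$ \emph{good} if $J$ is critical and $\omega_J(z\circ\gf)\ge\alpha_J-C\eta$. If the constant $C$ is large enough, then the embeddings that are not good contribute $o(1)$ to $\Gamma(F)$.
\end{lemma}

\begin{proof}
Fix $J$, a choice of pieces, and labels $z_u\in Z$ for $u\in V(J)$. Let $N$ be the number of embeddings with these labels. We write $\lesssim$ for inequalities up to a factor $R^{O(\eta)}$.

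By \eqref{basic}, a piece $P$ can be mapped into $F$, respecting the labels, in $\lesssim d^{v_P}R^{s}$ ways, where we may take
\begin{itemize}
\item $s=z_u$ if $P$ is the vertex $u$;
\item $s=\min(1,z_u+z_{u'})$ if $P$ is the edge $uu'$;
\item $s=(v_P-1)/2+\min(z_u,1-z_u)$ if $P$ is an odd cycle and $u$ is any of its vertices.
\end{itemize}
For a cycle, we first map a perfect matching of all vertices but one. The last vertex is either $u$, chosen by its label, or a neighbour of $u$, chosen among the neighbours of the image of $u$.

In each case $s\le\alpha_P$, so $N\lesssim d^{v_J}R^{\alpha_J}$. There are $L^{O(1)}$ choices of labels, so by \eqref{sigma} the non-critical $J$ contribute $o(1)$. By \eqref{pilim}, the same holds for all choices of a critical $J$ and labels with $N<d^{v_J}R^{\alpha_J-\eta}$.

Suppose, then, that $N\ge d^{v_J}R^{\alpha_J-\eta}$. Every bound above must satisfy $s\ge\alpha_P-O(\eta)$. Thus $z_u=1-O(\eta)$ for a single vertex, $z_u+z_{u'}\ge1-O(\eta)$ for a piece that is an edge, and $z_u=\frac12+O(\eta)$ for every vertex of a cycle. In each of the three cases it follows that, when the image of a vertex $u\in P$ is given, the rest of $P$ can be mapped in $\lesssim d^{v_P-1}R^{\alpha_P-z_u}$ ways.

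Now let $uu'$ be an edge of $J$ joining two different pieces. Mapping this edge first gives
\[
N\lesssim d^{v_J}R^{\alpha_J+1-z_u-z_{u'}},
\]
so its excess is $O(\eta)$. The same is true for an edge between two vertices of one cycle. Hence only the pieces that are edges can have a larger excess, and for them $z_u+z_{u'}-\xi(uu')\ge1-O(\eta)$. Summing over the pieces and using \eqref{pieces}, we obtain $\omega_J(z)\ge\alpha_J-O(\eta)$.
\end{proof}

The \emph{core} $F^\circ$ of a seed $F$ is the union of the edge sets of its good embeddings, with the labels $z$ inherited from $F$. Let it have $m$ edges and $\nu$ non-isolated vertices, and define
\begin{equation}\label{V}
V:=\sum_{xy\in E(F^\circ)}\bigl(1-\kappa(z(x)+z(y)-1)_+\bigr)-\beta\nu .
\end{equation}
The following lemma is the main step.

\begin{lemma}\label{Lround}
For every seed, $V\ge(c_H(\delta-2\eps)-o(1))M$ and $m=O(V+M)$.
\end{lemma}

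\begin{proof}
Let $\tau$ be uniformly distributed on $(0,\frac12)$; expectations in this proof are over $\tau$. Define a weighting of $[n]$ by
\[
w^\tau(x):=\begin{cases}0,&z(x)<\tau,\\ \frac12,&\tau\le z(x)\le1-\tau,\\ 1,&z(x)>1-\tau.\end{cases}
\]
Then $\E w^\tau(x)=z(x)$. The rounding is monotone and commutes with $z\mapsto1-z$. Hence $w^\tau(x)+w^\tau(y)-1$ is always $\ge0$ if $z(x)+z(y)\ge1$, and always $\le0$ otherwise. Consequently,
\begin{equation}\label{linear}
\E\bigl(w^\tau(x)+w^\tau(y)-1\bigr)_+=(z(x)+z(y)-1)_+ .
\end{equation}
For a good embedding $\gf$ of $J$, it follows that $\alpha_J-\omega_J(w^\tau\circ\gf)$ has expectation at most $C\eta$. This variable is a non-negative multiple of $\frac12$, so $\gf$ is a tight copy for $w^\tau$ with probability $1-O(\eta)$.

Let $F^\tau$ be the graph on $[n]$ formed by the edges of those good embeddings that are tight for $w^\tau$. These embeddings are still induced in $F^\tau$. Hence $F^\tau$ is reduced, and $T^\tau:=(F^\tau,w^\tau,1/d,1/D)$ is a template. Moreover,
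\begin{equation}\label{lost}
\E|E(F^\circ)\setminus E(F^\tau)|=O(\eta m).
\end{equation}

By Lemma \ref{Lgood}, the good embeddings contribute at least $\delta-\eps-o(1)$ to $\Gamma(F)$. By Markov's inequality, with probability $1-O(\sqrt\eta)$ all but a fraction $\sqrt\eta$ of this contribution comes from embeddings that are tight for $w^\tau$. In that case \eqref{pilim} gives $\gain(T^\tau)\ge\delta-2\eps$ for large $n$, and so
\[
\val(F^\tau)=M\cost(T^\tau)\ge c_H(\delta-2\eps)M .
\]
Let $W$ be the expectation of $\val(F^\tau)$ plus the number of light edges of $F^\tau$. By the last inequality, Lemma \ref{Lmono} and \eqref{lost},
\begin{equation}\label{W}
W\ge(c_H(\delta-2\eps)-o(1))M,\qquad W\ge(c_0-o(1))m .
\end{equation}

It remains to compare $V$ with $W$. By \eqref{linear} and \eqref{lost}, their edge terms differ by $O(\eta m)$. The vertex terms matter only in (C), where $d=1$ and $R=M$. There \eqref{basic} shows that at most $\eta^{-1}M^{1-\eta}=o(M)$ vertices have $z(x)\le1-2\eta$. Each other vertex is a leaf with probability at least $1-2\eta$. Using \eqref{lost} and $\nu\le2m$, we find that the expected number of non-isolated leaves of $F^\tau$ is at least $\nu-o(m+M)$.

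Thus $V\ge W-o(m+M)$. By the second inequality in \eqref{W}, this gives $V\ge(1-o(1))W-o(M)$, and both claims follow from \eqref{W}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
We bound the probability that $G$ contains the core of a seed. The \emph{type} of a core consists of the numbers $n_\zeta$ of its non-isolated vertices with label $\zeta$, and the numbers $m_{\zeta\zeta'}$ of its edges with labels $\zeta\le\zeta'$. The type determines $m$, $\nu$ and $V$. There are $n^{O(L)}=\me^{o(ML)}$ types, because $M$ is at least a positive power of $n$. The number of cores of a given type is at most
\begin{equation}\label{count}
\prod_\zeta\binom n{n_\zeta}\prod_{\zeta\le\zeta'}\binom{n_\zeta n_{\zeta'}}{m_{\zeta\zeta'}} .
\end{equation}

We use $\binom Nk\le(\me N/k)^k$ and the inequality
\begin{equation}\label{elem}
\sum_{i=1}^qk_i\log\frac{\me K}{k_i}\le K+\sum_{i=1}^qk_i\log q ,
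\end{equation}
which follows from $k\log(\me A/k)\le A$ with $A=K/q$. Taking $K=D\le M$ in \eqref{elem}, we see that the logarithm of the first product in \eqref{count} is at most
\[
\nu\log(n/D)+M+O(m\log L).
\]
By \eqref{basic}, $n_\zeta n_{\zeta'}\le MR^{\zeta+\zeta'-1+2\eta}$. Taking $K=M$, we see that the logarithm of the second product is at most
\[
\sum_{\zeta\le\zeta'}m_{\zeta\zeta'}\bigl((\zeta+\zeta'-1)_++2\eta\bigr)\log R+M+O(m\log L).
\]

Each core is contained in $G$ with probability $\me^{-mL}$. Recall that $\log R=(\kappa+o(1))L$ and $\log(n/D)=(\beta+o(1))L$. By \eqref{V} and Lemma \ref{Lround}, the probability that $G$ contains a core of the given type is therefore at most
\[
\exp\bigl(-L(V-o(m+M))\bigr)\le\exp\bigl(-(c_H(\delta-2\eps)-o(1))ML\bigr).
\]
Summing over the types and using Lemma \ref{Lseed}, we obtain
\[
-\log\P(\cU)\ge(c_H(\delta-2\eps)-o(1))ML .
\]
Since $\eps$ is arbitrary and $c_H$ is continuous, this and \eqref{lower} prove the theorem.
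\end{proof}

\end{document}
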